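\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\1}{\mathbf 1}
\newcommand{\SM}{\textbf{SM}}
\allowdisplaybreaks

\begin{document}
\title[Front speeds of stochastic particle models]{How the front speed of a stochastic particle model approaches the Fisher--KPP speed in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Particle-based stochastic reaction-diffusion models with branching and coalescence are approximated, at large density $N$, by the Fisher--KPP equation, whose fronts travel at speed $2$. Brunet, Derrida, Mueller and Munier predicted the first two corrections to this speed in one dimension. We prove their prediction for the Doi model of $A\to2A$, $2A\to A$, and we find its form in $\R^d$. The population spreads in every direction at speed
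\[
2-\frac{\pi^2}{\log^2N}+\frac{3(d+1)\pi^2\log\log N}{\log^3N}+O\Big(\frac{\log\log\log N}{\log^3N}\Big),
\]
uniformly over a polynomial range of reaction radii. The model is not monotone. We recover a comparison principle by bounding its short-range interaction with a local reaction term.
\end{abstract}
\maketitle

\section{Introduction}
Particle-based stochastic reaction-diffusion (PBSRD) models follow individual molecules, which diffuse and may react when they are close \cite{D76}. Their large-population limits are nonlocal equations \cite{IMS20a}. Isaacson, Ma and Spiliopoulos \cite{IMS20b} showed that, for averaging kernels of range $\epsilon$, these equations are within $O(\epsilon^2)$ of the standard reaction-diffusion model (\SM) on bounded time intervals. For the reactions $A\to2A$ and $2A\to A$, the \SM{} is the Fisher--KPP equation
\begin{equation}\label{eq:SM}
\partial_tu=\Delta u+u-u^2,
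\end{equation}
whose compactly supported data spread at speed $2$ \cite{AW78}.

Estimates on bounded time intervals do not determine the speed of the particle model, because the front is pulled by a few leading particles. Brunet and Derrida \cite{BD97} predicted that, in one dimension and at density $N$, the speed is reduced by $\pi^2/\log^2N$. Brunet, Derrida, Mueller and Munier \cite{BDMM06} then argued that fluctuations add a second universal term, giving
\begin{equation}\label{eq:BDMM}
2-\frac{\pi^2}{\log^2N}+\frac{6\pi^2\log\log N}{\log^3N}+\cdots.
\end{equation}

Our main result, Theorem~\ref{thm:main}, proves \eqref{eq:BDMM} for the PBSRD model and extends it to $\R^d$, where the coefficient $6$ becomes $3(d+1)$. The following heuristic, which is not used in the proofs, explains this value. The leading particles occupy a strip of width $L$ ahead of the saturated region, and confinement to it costs $\pi^2/L^2$ in speed. A unit area of front sends a particle across the strip at rate $Ne^{-L}$. The width adjusts until there is one crossing per time $L^3$ in the lateral area $L^{3(d-1)/2}$ that diffusion explores in that time. Hence $e^L\approx NL^{3(d+1)/2}$.

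The closest earlier results are one-dimensional. Mueller, Mytnik and Quastel \cite{MMQ11} proved the first correction for the Fisher--KPP equation with Wright--Fisher noise. Their error is $O(\log\log N/\log^3N)$, which leaves the second coefficient undetermined. B\'erard and Gou\'er\'e \cite{BG10} proved the first correction for branching random walks in which the $N$ rightmost particles are selected. The width $\log N+3\log\log N$ appears rigorously for branching Brownian motion with absorption \cite{BBS13}, and with selection of the $N$ rightmost particles on the time scale $\log^3N$ \cite{M16}. In those particle systems the regulation is global, or is imposed by a barrier. Our model regulates itself locally, and is a Brownian version of the Bolker--Pacala model \cite{BP97,E04}. For a random walk version, Maillard and Penington \cite{MP24} proved survival and a shape theorem at high density, without identifying the correction to the speed. To our knowledge, the second coefficient in \eqref{eq:BDMM} has not been established for a spatial model with local interaction, and the law in dimensions $d\ge2$ is new.

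One step of our proof parallels the idea of \cite{IMS20b}: replace a short-range averaging kernel by a local reaction term, and control the difference with a Gronwall estimate that is uniform in $\epsilon$. We make our comparison in one-sided form, over unit time intervals, and with weights that follow the front. It places the particle density below a solution of an \SM, up to a small error, and so supplies the comparison principle that the particle model lacks. Local averages were used in a similar way for the deterministic nonlocal equation by Hamel and Ryzhik \cite{HR14}. We also borrow the product martingales of \cite{McK75} and the weights $e^{s}\sin(\pi s/L)$ of \cite{BBS13}. Our upper bound is modeled on the fractional moment method for directed polymers \cite{L10}.

Section~\ref{S:setup} gives the model and the comparison lemmas. Section~\ref{S:main} states the theorem and derives it from three propositions, which are proved in Sections~\ref{S:upper}--\ref{S:growth}. The appendices prove the lemmas of Section~\ref{S:setup}.

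\section{General Setup and Main Assumptions}\label{S:setup}
A configuration is a finite nonzero counting measure $\xi=\sum_i\delta_{x_i}$ on $\R^d$, $d\ge1$. We write $x=(x^1,x')\in\R\times\R^{d-1}$, and for $d=1$ all lateral variables are absent. Particles diffuse with generator $\Delta$ and split at rate $1$. With $K^\epsilon=\epsilon^{-d}K(\cdot/\epsilon)$, each pair coalesces at rate $2K^\epsilon(x_i-x_j)/N$, and the product is placed at one of the two positions with equal probability. Thus particle $i$ dies at rate
\[
m_i=\frac1N\sum_{j\ne i}K^\epsilon(x_i-x_j),
\]
and the process $\xi_t$ has generator
\[
\A F(\xi)=\sum_i\Big[\Delta_{x_i}F+F(\xi+\delta_{x_i})-F(\xi)+m_i\big(F(\xi-\delta_{x_i})-F(\xi)\big)\Big].
\]
It is dominated by branching Brownian motion and never dies out. Its filtration is $(\F_t)$.

\begin{assumption}\label{a:K}
The kernel $K$ is bounded, even, nonnegative and supported in the unit ball, with $\int K=1$. It is bounded below by a positive constant on a ball $B(0,r_0)$, $r_0\le1$.
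\end{assumption}

\begin{assumption}\label{a:eps}
For a fixed $\theta\in(0,1]$ we have $\epsilon\le1$ and $N\epsilon^{d+2}\ge N^\theta$.
\end{assumption}

These include the Doi kernel, a multiple of the indicator of a ball. They allow both a fixed radius and a radius that shrinks polynomially in $N$. We set
\[
\Lambda=\log N,\qquad Z=(\log\Lambda)^2,\qquad M=N\epsilon^d,\qquad c_d=\tfrac32(d+1).
\]
Throughout, $N$ is large. Constants $c,C$, and those implicit in $\asymp$ and $O(\cdot)$, depend only on $d,K,\theta$ unless indicated.

\subsection{Comparison with the SM}
Fix a smooth probability density $\eta$ supported in $B(0,r_0/2)$. Put $\eta_i=N^{-1}\eta^\epsilon(\cdot-x_i)$, and define the concentration fields at scales $\epsilon$ and $1$ by
\[
u=\sum_i\eta_i,\qquad \tilde u=\eta*u.
\]
By It\^o's formula there is a martingale $\mathcal M$ with
\begin{equation}\label{eq:u}
du=\Big(\Delta u+u-\sum_im_i\eta_i\Big)dt+d\mathcal M,\qquad
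d\langle\mathcal M(x)\rangle=\sum_i\big(2|\nabla\eta_i|^2+(1+m_i)\eta_i^2\big)(x)\,dt.
\end{equation}

\begin{lemma}\label{lem:local}
There are $c_1,c_2>0$ such that the following hold for every configuration.
\begin{enumerate}
\item[(a)] $\sum_im_i\eta_i\ge c_1u^2-Cu/M$.
\item[(b)] If $g>0$ and $V\ge0$ satisfy $|\nabla g|\le C_gg$ and $|\nabla V|\le V$, then
\[
\sum_ig(x_i)\big(2m_i-V(x_i)\big)_+\le CN\int g\,(u-c_2V)_+^2\,dx,
\]
where $C$ depends on $C_g$ and $c_2$ does not.
\item[(c)] For each $b>0$, a unit cube contains at most $C_bN$ particles with $m_i\le b$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:SM}
There are a constant $C_1$, a kernel $\Gamma=Ce^{-|x|^2/8}$ and a random field $f\ge0$ such that
\begin{equation}\label{eq:cmp}
u(t)\le\min\{C_1,\Gamma*\tilde u(t-1)\}+f(t),\qquad t\ge1.
\end{equation}
If $g(t,x)>0$ satisfies $|\partial_tg|+|\nabla g|+|\Delta g|\le C_gg$ and $\tau$ is a bounded stopping time, then, with $C$ depending on $C_g$,
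\[
\E\int_1^{\tau\vee1}\!N\!\int gf^2\,dx\,dt\le CN^{-\theta}\,\E\int_0^\tau\sum_ig(t,x_i)(1+m_i)\,dt.
\]
\end{lemma}

\subsection{Weights that follow the front}
Let $V(s)=V_0\min(1,e^{-s/2})$, regarded also as a function of $x$ through $s=x^1$. Choose $c_3\in(0,c_2]$ with $c_3\Gamma*V\le c_2V$. This choice does not depend on $V_0$, so we may then fix
\[
V_0=\max(2,2C_1/c_3),\qquad\gamma=1+\sqrt{2V_0}\ge3.
\]
The function $V$ will serve as an allowance for the death rate behind the front.

\begin{lemma}\label{lem:weights}
For large $L$ there are a speed $v=v_L=2\lambda$, with $1-\lambda^2=\pi^2/L^2+O(L^{-3})$, and a strictly increasing function $g=g_L>0$, which is $C^1$ and piecewise $C^2$, such that:
\begin{enumerate}
\item[(G1)] $g'+|g''|\le Cg$.
\item[(G2)] $g\asymp e^{\gamma s-L}$ for $s\le0$, \ $g\asymp e^{s-L}(1+\min(s,L-s))$ for $0\le s\le L$, \ and $g\asymp1+s-L$ for $s\ge L$.
\item[(G3)] $\mathcal R:=g''-(g')^2-vg'+1-e^{-g}\ge(V+L^{-3})g$ wherever $g\le L$.
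\end{enumerate}
Moreover, if $0\le s_0<s_1\le L$ and $\ell=s_1-s_0$ is large, there is a $C^2$ function $G>0$ such that:
\begin{enumerate}
\item[(G4)] $|G'|\le CG$ and $G\le C\min(g,e^{s_1-L})$. Also $G\ge ce^{s_1-L}$ for $|s-s_1|\le1$, and $G\le Ce^{s_+-s_0}g$ for $s\le s_0$.
\item[(G5)] $G''-vG'+G\ge\big(V(s-s_0)+\1_{|s-s_1|\le1}-C(\ell^{-2}-L^{-2}+\ell^{-3})\big)G$.
\end{enumerate}
\end{lemma}

We use two widths $L$, each with a time lag $T_0$:
\begin{equation}\label{eq:widths}
\text{coarse: } L_c=\tfrac\theta2\Lambda,\ T_0=1;\qquad
\text{fine: } e^{L_f}=N\Lambda^{c_d}(\log\Lambda)^{-7d},\ T_0=L_f^2.
\end{equation}
The corresponding speeds are denoted by $v_c<v_f$.

\section{Main Results}\label{S:main}
For a unit vector $e$ let $R_e(t)=\max_ix_i(t)\cdot e$, and set
\[
v_N^*=2-\frac{\pi^2}{\log^2N}+\frac{3(d+1)\pi^2\log\log N}{\log^3N},\qquad
\varrho_N=\frac{\log\log\log N}{\log^3N}.
\]

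\begin{theorem}\label{thm:main}
Under Assumptions~\ref{a:K} and~\ref{a:eps} there are $C$ and $N_0$, depending only on $d,K,\theta$, with the following property. For $N\ge N_0$ and any initial configuration, almost surely, for every unit vector $e$,
\[
v_N^*-C\varrho_N\le\liminf_{t\to\infty}\frac{R_e(t)}t\le\limsup_{t\to\infty}\frac{R_e(t)}t\le v_N^*+C\varrho_N.
\]
\end{theorem}

\begin{remark}
Equivalently, after enlarging $C$, the convex hull of the population at time $t$ eventually lies between the centered balls of radii $(v_N^*\pm C\varrho_N)t$. To this order the speed depends on neither $K$ nor $\epsilon$. We do not prove that the upper and lower limits coincide.
\end{remark}

For the lower bound we measure the position of the population by
\[
X=\gamma^{-1}\log W,\qquad W=N\int e^{\gamma x^1}u\,dx\asymp\sum_ie^{\gamma x_i^1}.
\]
Proposition~\ref{prop:crude} limits how fast $X$ can move. Proposition~\ref{prop:growth} shows that a front which has not recently retreated will advance. We combine them by looking at a time when the front is furthest ahead in a moving frame.

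\begin{proof}[Proof of Theorem~\ref{thm:main}]
The assumptions and constants are invariant under rotation, and $|R_e-R_{e'}|\le|e-e'|\max_i|x_i|$. It therefore suffices to treat the first coordinate direction, and we write $R=R_{e_1}$. If $L=\Lambda+c_d\log\Lambda+O(\log\log\Lambda)$, then
\begin{equation}\label{eq:expand}
2-\pi^2/L^2+O(\Lambda^{-3})=v_N^*+O(\varrho_N).
\end{equation}
So the upper bound follows from Proposition~\ref{prop:upper}. We show that $\liminf R(t)/t\ge v_f-C\Lambda^{-3}$.

\emph{Step 1: a good event.} For either width in \eqref{eq:widths}, let $b(t)$ be the unique $a$ with $\sum_ig_L(x_i^1(t)-a)=Z$. By (G2), $g_L(s)\le Ce^{\gamma s}$ for all $s$, and $g_L(s)\ge ce^{\gamma s-(2\gamma+1)L}$ for $s\le2L$. Also $g_L(s)\le Z$ forces $s\le2L$. Hence
\begin{equation}\label{eq:bX}
|b(t)-X(t)|\le C\Lambda.
\end{equation}
Let $C_0$ be the constant in Proposition~\ref{prop:crude}. Choose $C_3$ with $v_c+C_0\le C_3$ and $(v_f-v_c)L_f^2\le C_3$, and put $C_4=2C_3+3$. By (G1) we can fix $B\ge1$ with $g_L(s+C_4+1)\le Bg_L(s)$ for all $s$. Let $T=3BL^3$.

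For integers $n,a$ put $z_a(t)=\sum_ig_L(x_i^1(t)-a-v_Lt)$. Call $(n,a)$ \emph{bad} if $z_a\le Z$ on $[n,n+T]$ and $z_a\ge Z/B$ at some time in $[n+T_0,n+T_0+1]$. By Proposition~\ref{prop:growth}, this has probability at most $\Lambda^{-20}$ given $\F_n$.

Let $T_*=\lceil\Lambda^6\rceil$ and $J=[t_0,t_0+T_*]$, where $t_0\ge1$ is an integer. Let $\mathcal G$ be the event that, for every integer $n\in J$:
\begin{itemize}
\item the bound \eqref{eq:crude} holds with $k=\Lambda$;
\item for both widths, no $(n,a)$ with $|a+v_Lt_0-X(t_0)|\le\Lambda^7$ is bad.
\end{itemize}
A union bound gives $\PP(\mathcal G^c\mid\F_{t_0-1})\le\Lambda^{-6}$.

\emph{Step 2: improving a speed bound.} Say that $X$ \emph{has speed} $(w,D)$ if $X(t_2)-X(t_1)\ge w(t_2-t_1)-D$ for all $t_1\le t_2$ in $J$. We claim that on $\mathcal G$, for either width and with $v=v_L$,
\begin{equation}\label{eq:improve}
\text{speed }(w,D)\text{ with }0\le(v-w)T_0\le C_3\quad\Longrightarrow\quad\text{speed }\big(v,C(D+\Lambda^3)\big).
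\end{equation}
Put $\mu=(C_3+1)/T_0$ and $T_1=T_0(D+C'\Lambda)$, with $C'$ a large constant. If $t_2-t_1\le T_1$, the conclusion is immediate. Otherwise consider
\[
\Phi(t)=b(t)-vt+\mu\min(t-t_1,T_1),\qquad t_1\le t\le t_2,
\]
and choose $t_*$ with $\Phi(t_*)\ge\sup\Phi-1$. For $t\le t_1+T_0+1$, the hypothesis and \eqref{eq:bX} give
\[
\Phi(t_1+T_1)-\Phi(t)\ge(T_1-T_0-1)/T_0-D-C\Lambda>1.
\]
Thus $t_*>t_1+T_0+1$.

Suppose that $t_*\le t_2-T$, and let $n=\lfloor t_*-T_0\rfloor$. Then $[n,n+T]\subset[t_1,t_2]$, and on this interval
\[
b(t)-vt\le b(t_*)-vt_*+1+\mu(T_0+1)\le b(t_*)-vt_*+C_4.
\]
Let $a$ be the ceiling of the right side. Then $z_a\le Z$ on $[n,n+T]$ and $z_a(t_*)\ge Z/B$, so $(n,a)$ is bad. By \eqref{eq:crude} and \eqref{eq:bX} we have $|a+vt_0-X(t_0)|\le C\Lambda^6$, which contradicts $\mathcal G$.

Hence $t_*>t_2-T$. We now use $\Phi(t_*)\ge\Phi(t_1)-1$ on $[t_1,t_*]$ and the hypothesis on $[t_*,t_2]$. This gives
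\[
X(t_2)-X(t_1)\ge v(t_2-t_1)-\mu T_1-(v-w)T-D-C\Lambda,
\]
which proves \eqref{eq:improve}.

On $\mathcal G$, \eqref{eq:crude} shows that $X$ has speed $(-C_0,3\Lambda)$. Applying \eqref{eq:improve} with the coarse width and then with the fine width, we find that it has speed $(v_f,C\Lambda^3)$.

\emph{Step 3: law of large numbers.} Let $n_j=1+jT_*$ and $Y_j=\min\{0,X(n_{j+1})-X(n_j)-v_fT_*\}$. Proposition~\ref{prop:crude} gives $\E[Y_j^2\mid\F_{n_j-1}]\le CT_*^2$. By Step 2 and the Cauchy--Schwarz inequality,
\[
\E[Y_j\mid\F_{n_j-1}]\ge-C\Lambda^3-CT_*\Lambda^{-3}\ge-CT_*\Lambda^{-3}.
\]
Since $Y_j$ is $\F_{n_{j+2}-1}$-measurable, the martingale strong law applies to even and odd $j$ separately. Proposition~\ref{prop:crude} and the Borel--Cantelli lemma control the times between the $n_j$. We obtain $\liminf X(t)/t\ge v_f-C\Lambda^{-3}$ almost surely.

\emph{Step 4: from $X$ to $R$.} We have $X\le R+\gamma^{-1}\log|\xi_t|+C$, where $|\xi_t|$ is the number of particles. It remains to show that $\log|\xi_t|=o(t)$. For $\alpha\in(0,1]$ let $w_\alpha=\exp(-\alpha\sqrt{1+|x|^2})$. By Lemma~\ref{lem:local}(c),
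\[
\A\sum_iw_\alpha(x_i)\le\sum_iw_\alpha(x_i)(C-m_i)\le C_\alpha N.
\]
The maximal inequality and the Borel--Cantelli lemma give $\sum_iw_\alpha(x_i(t))\le(t+1)^3$ for large $t$. By the upper bound, all particles eventually lie within distance $Ct$ of the origin. Therefore $\limsup t^{-1}\log|\xi_t|\le C\alpha$, and we let $\alpha\to0$.
\end{proof}

\section{Upper Bound on the Speed}\label{S:upper}
\begin{proposition}\label{prop:upper}
Let $e^L=N\Lambda^{c_d}(\log\Lambda)^d$. Almost surely, $\limsup_{t\to\infty}R(t)/t\le2-\pi^2/L^2+C\Lambda^{-3}$.
\end{proposition}

\begin{proof}
In this proof put $k=\pi/L$, $\lambda=\sqrt{1-k^2}$ and $v=2\lambda$. The function $e^{\lambda s}\sin(k(s+1))$ solves $\psi''-v\psi'+\psi=0$. It increases on $[0,s_*]$ to a maximum at $s_*=L-2+o(1)$, where the sine equals $k$. On $[0,s_*]$ let $\psi$ be the multiple of it with $\psi(s_*)=1$. Set $\psi=1$ for $s\ge s_*$, and $\psi=\psi(0)e^{\kappa s}$ for $s\le0$, where $\kappa=\lambda+k\cot k\in[1,2]$. Then $\psi$ is $C^1$ and nondecreasing, and
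\begin{equation}\label{eq:psi}
\psi(0)\le Ce^{-L},\qquad\psi(s)\ge c\min(1,e^{s-L})\quad(s\ge0).
\end{equation}

We bend the level sets of $\psi$ with the convex function $h(x')=(1+|x'|^2/L^3)^{1/2}$, which satisfies $|\nabla h|^2\le L^{-3}$. For $(a,y)\in\R\times\R^{d-1}$ put
\[
s_i=x_i^1-a-h(x_i'-y),\qquad\psi_i=\psi(s_i),\qquad\Psi_{a,y}=1-\prod_i(1-\psi_i).
\]
We have $\Delta_{x_i}\psi_i=(1+|\nabla h|^2)\psi''-\psi'\Delta h$, and $\psi''\le v\psi'$ for $s>0$. Hence, with $v_+=v(1+L^{-3})$,
\[
\Delta_{x_i}\psi_i+\psi_i(1-\psi_i)\le v_+\psi'(s_i)+9\psi_i\1_{s_i\le0}.
\]
Call particle $i$ \emph{uncrowded} if $m_i\le9$. Then
\begin{align*}
\A\Psi_{a,y}&=\sum_i\Big(\prod_{j\ne i}(1-\psi_j)\Big)\big[\Delta_{x_i}\psi_i+\psi_i(1-\psi_i)-m_i\psi_i\big]\\
&\le-v_+\partial_a\Psi_{a,y}+9\sum_{i\text{ uncrowded}}\psi_i\1_{s_i\le0}.
\end{align*}
Let $\alpha=1/\log\Lambda$ and $F=\iint e^{\alpha a}\Psi_{a,y}\,da\,dy$, which is finite. Since $\int e^{-\alpha h}\le C(L^{3/2}/\alpha)^{d-1}$, integration gives
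\begin{equation}\label{eq:AF}
\A F\le\alpha v_+F+CNe^{-L}(L^{3/2}/\alpha)^{d-1}\sum_U\nu_Ue^{\alpha x_U}.
\end{equation}
Here $U$ runs over the unit lattice cubes, $x_U$ is the least first coordinate in $U$, and $N\nu_U$ is the number of uncrowded particles in $U$. By Lemma~\ref{lem:local}(c), $\nu_U\le C$.

We bound the last sum by $CF$. Consider a column of cubes parallel to the first axis in which some $\nu_U>0$, and let $b=\max(x_U+\log\nu_U)$ over the column. Then $\nu_U\le\min(C,e^{b-x_U})$, so the column contributes at most $C\alpha^{-1}e^{\alpha b}$ to the sum. Now let $y$ lie in the base of the column, and let $a\le b-2-\log(e^L/N)$. Each particle in the maximizing cube $U$ has $s_i\ge\log(e^L/(N\nu_U))\ge0$. By \eqref{eq:psi} it has $\psi_i\ge c/(N\nu_U)$, and therefore $\Psi_{a,y}\ge c$. So this set of $(a,y)$ contributes at least
\[
c\alpha^{-1}e^{\alpha b}(Ne^{-L})^\alpha\ge c\alpha^{-1}e^{\alpha b}
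\]
to $F$. These sets are disjoint for different columns, which proves the bound.

By the choice of $L$, \eqref{eq:AF} becomes $\A F\le\alpha(v_++C\Lambda^{-3})F$. Thus $F(\xi_t)e^{-\alpha(v_++C\Lambda^{-3})t}$ is a nonnegative supermartingale, and so is almost surely bounded. Finally $F\ge ce^{\alpha(R-L)}$, because $\psi=1$ beyond $s_*$.
\end{proof}

\section{A Uniform Bound on Retreats}\label{S:crude}
Coalescence can destroy a large part of $W$ very quickly if the weight sits in a dense cluster. We show that after one unit of time such clusters are unlikely, whatever the starting configuration.

\begin{proposition}\label{prop:crude}
There is $C_0$ such that, for $n\ge1$ and $k\ge0$, with probability at least $1-Ce^{-k}$ given $\F_{n-1}$,
\begin{equation}\label{eq:crude}
|X(t)-X(n)|\le C_0(t-n)+k\qquad\text{for all }t\ge n.
\end{equation}
\end{proposition}

\begin{proof}
Put $w=e^{\gamma x^1}$, and let $W_i=N\int w\eta_i$, so that $W=\sum_iW_i$. Let $\nu$ be the probability measure $Nwu\,dx/W$. For an integer $q\ge2$ to be fixed, set
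\[
Y=N\int wu^q,\qquad H=W+Y,\qquad P=H/W=1+\nu(u^{q-1}).
\]
We claim that, for $j\in\{1,2\}$,
\begin{equation}\label{eq:ratio}
\A(HW^{-j})\le W^{1-j}\big(C-\nu(u^q)\big).
\end{equation}

\emph{Motion.} Since $|\nabla\eta|^2\le C\eta$, we have $\sum_i|\nabla\eta_i|^2\le Cu/(M\epsilon^2)\le Cu$. Also $qu^{q-1}\Delta u\le\Delta u^q$ and $N\int wu^{q-1}\le H$. Hence $\sum_i\Delta_{x_i}H\le C_qH$. Next, $|\nabla_{x_i}W|=\gamma W_i$ and $|\nabla\eta_i|\le C/(M\epsilon)\le C$, so
\[
\sum_i|\nabla_{x_i}H||\nabla_{x_i}W|\le C_qHW,\qquad\sum_i\Delta_{x_i}W^{-j}\le CW^{-j}.
\]
Motion therefore contributes at most $C_qHW^{-j}$.

\emph{Births.} A birth increases $W$, and $(u+\eta_i)^q-u^q\le C_qu^{q-1}\eta_i$. Births contribute at most $C_qHW^{-j}$.

\emph{Deaths.} If $m_i>0$, particle $i$ has a neighbor within distance $1$, so $W-W_i\ge e^{-\gamma}W_i$. Its death thus raises $W^{-j}$ by at most $CW^{-j}W_i/W$. Lemma~\ref{lem:local}(b), with $V=0$, gives $\sum_im_iW_i/W\le C\nu(u)$. These constants do not depend on $q$. Where $u\ge1$ we have $\eta_i\le C/M\le u/q$, and so $u^q-(u-\eta_i)^q\ge\frac q4u^{q-1}\eta_i$. By Lemma~\ref{lem:local}(a), deaths decrease $Y$ at rate at least
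\[
\frac{c_1q}8N\int wu^{q+1}\1_{u\ge1}\ge\frac{c_1q}8W\big(\nu(u^q)-1\big).
\]

Altogether,
\[
\A(HW^{-j})\le W^{1-j}\Big[\big(C_q+C\nu(u)\big)\big(1+\nu(u^{q-1})\big)-\frac{c_1q}8\big(\nu(u^q)-1\big)\Big].
\]
By H\"older's inequality, $\nu(u)(1+\nu(u^{q-1}))\le1+2\nu(u^q)$. Fixing $q$ large and using Young's inequality proves \eqref{eq:ratio}.

For $j=1$, \eqref{eq:ratio} gives $\A P\le C-(P-1)^{q/(q-1)}$. By Jensen's inequality, $y(t)=\E(P(t)-1)$ satisfies $y'\le C-y^{q/(q-1)}$. Hence $y(1)\le C$ for every initial configuration, that is, $\E[P(n)\mid\F_{n-1}]\le C$. For $j=2$ it gives $\A(P/W)\le CP/W$. We also have $\A W\le CW$. So $e^{-Ct}P/W$ and $e^{-Ct}W$ are nonnegative supermartingales. With conditional probability at least $1-Ce^{-k}$, we have $P(n)\le e^k$, and neither supermartingale grows by more than a factor $e^k$ after time $n$. Since $P\ge1$ and $\gamma\ge2$, this implies \eqref{eq:crude}.
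\end{proof}

\section{Growth Ahead of the Front}\label{S:growth}
Take either pair $(L,T_0)$ from \eqref{eq:widths}, and write $g=g_L$ and $v=v_L$. We work in the moving coordinate $s=x^1-vt$, and $g$ and $V$ are functions of $s$. Put $g_i=g(s_i)$ and $z(t)=\sum_ig_i$. Constants in this section may depend on $B$.

\begin{proposition}\label{prop:growth}
Fix $B\ge1$ and let $T=3BL^3$. For large $N$ and every initial configuration,
\[
\PP\big(z\le Z\text{ on }[0,T],\ \ z\ge Z/B\text{ at some time in }[T_0,T_0+1]\big)\le\Lambda^{-20}.
\]
\end{proposition}

We may assume that $z(0)\le Z$. Let $\tau=T\wedge\inf\{t:z(t)>Z\}$, and let $\mathcal Z$ be the event that $z\le Z$ on $[0,T]$. We call a statement \emph{likely} if the probability that $\mathcal Z$ occurs and the statement fails is at most $C\Lambda^{-21}$. All martingales are stopped at $\tau$, and all pathwise statements are made on $\mathcal Z$.

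By (G1), the drift of $z$ is at most $Cz-\sum_ig_im_i$. Since $z\ge0$,
\begin{equation}\label{eq:deaths}
\E\int_0^\tau\sum_ig_i(1+m_i)\,dt\le CZT\le\Lambda^4.
\end{equation}
Lemma~\ref{lem:SM} and Markov's inequality show that it is likely that
\begin{equation}\label{eq:likely}
\int_0^T\sum_ig_i(1+m_i)\,dt\le\Lambda^{25},\qquad N\int_1^T\!\!\int gf^2\,dx\,dt\le N^{-\theta/2}.
\end{equation}
Nearby particles have comparable weights, so we also have the pointwise bounds
\begin{equation}\label{eq:point}
m_i\le\frac{CZ}{Mg_i},\qquad\tilde u\le\frac{CZ}{Ng}.
\end{equation}
The main task is to bound the deaths in excess of the allowance $V$,
\[
Q(t)=\sum_ig_i\big(2m_i-V(s_i)\big)_+,\qquad I(t)=\int_{T_0}^tQ(t')\,dt'.
\]

\begin{lemma}\label{lem:loss}
It is likely that $I(T)\le1$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
Let $\sigma$ be the first time in $[T_0,T_0+1]$ at which $z\ge Z/B$. On the event that $\sigma$ exists, It\^o's formula shows that
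\[
\exp\Big(z(\sigma)-z(t)+\int_\sigma^t\sum_i\big[\mathcal R(s_i)-m_i(e^{g_i}-1)\big]dt'\Big),\qquad t\ge\sigma,
\]
is a nonnegative local martingale started at $1$. It stays below $e^{Z/(4B)}$ except with probability $e^{-Z/(4B)}\le\Lambda^{-21}$.

If $g_i\le1$, then $e^{g_i}-1\le2g_i$. At most $Z$ particles have $g_i>1$, and by \eqref{eq:point} they contribute at most $CZ^2e^Z/M\le N^{-\theta/2}$ to $\sum_im_i(e^{g_i}-1)$. By (G3), the integrand is therefore at least $L^{-3}z-Q-N^{-\theta/2}$. With Lemma~\ref{lem:loss}, it is likely that, if $\sigma$ exists,
\[
z(t)\ge\frac Z{2B}+L^{-3}\int_\sigma^tz\,dt'\qquad\text{for }\sigma\le t\le T.
\]
This gives $z(T)\ge(T-T_0-1)Z/(2BL^3)>Z$, which is impossible on $\mathcal Z$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:loss} for the coarse width]
By \eqref{eq:point} and (G2), particles with $s_i\ge0$ have $m_i\le CZN^{-\theta/2}$. They contribute at most $CZ^2N^{-\theta/2}$ to $Q$. For the others, $V(s_i)=V_0$. We apply Lemma~\ref{lem:local}(b) with the constant $V_0$. Since $u\le C_1+f$ and $c_2V_0\ge C_1$, they contribute at most $CN\int gf^2$. Now use \eqref{eq:likely}.
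\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:loss} for the fine width]
Set
\[
p=1+\frac1d,\qquad L'=L-(8d+30)\log L,\qquad S(t)=e^{L'-L}\int_0^t\#\{i:|s_i-L'|\le1\}\,dt'.
\]
We bound $I$ in terms of $S$, and then $S$ in terms of $I$.

\emph{Step 1: reduction to the unit scale.} Lemma~\ref{lem:local}(b) and \eqref{eq:cmp} give
\[
Q(t)\le CN\int g\,\big(\Gamma*\tilde u(t-1)-c_2V\big)_+^p+CN\int gf(t)^2.
\]
At a fixed point of $\R^d$, passing from time $t$ to time $t-1$ increases $g$ and decreases $V$. Also $c_3\Gamma*V\le c_2V$ and $\Gamma*g\le Cg$. By Jensen's inequality and \eqref{eq:likely},
\begin{equation}\label{eq:reduce}
I(t)\le o(1)+CN\int_{T_0-1}^{t-1}\!\int g\,(\tilde u-c_3V)_+^p\,dx\,dt'.
\end{equation}
On $s\ge L/2$, \eqref{eq:point} gives $\tilde u\le N^{-1/3}$. Since $N\int g\tilde u\le CZ$, this region contributes $o(1)$. On $s\le0$ we use
\begin{equation}\label{eq:back}
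\tilde u\le C_1+\eta*f\le c_3V+\eta*f.
\end{equation}

\emph{Step 2: the mild formulation in a strip.} Put $\omega=e^{\lambda s}\tilde u$ and $\kappa^2=1-\lambda^2$. Dropping the deaths in \eqref{eq:u}, we find in the moving frame that
\[
d\omega\le(\Delta\omega+\kappa^2\omega)\,dt+e^{\lambda s}\,d(\eta*\mathcal M).
\]
We apply Duhamel's formula on $0<s<L'$, starting at time $1$. Since $\pi/\kappa=L+O(1)$, we have $\kappa<\pi/L'$ and $\sin\kappa L'\ge\kappa$. The Dirichlet semigroup is thus positive and contracts $L^2$. The Poisson kernel of the wall $s=0$ has total mass
\[
h(s)=\frac{\sin\kappa(L'-s)}{\sin\kappa L'}\le1+s.
\]
Using $\omega\le C_1+\eta*f$ on that wall, we obtain
\begin{equation}\label{eq:duhamel}
\omega\le C_1h+\omega_1+\omega_2+\omega_3.
\end{equation}
Here $\omega_1$ is generated by the values of $\omega$ at time $1$ and on the wall $s=L'$. The term $\omega_2$ is generated by the values of $\eta*f$ on $s=0$, and $\omega_3$ is the stochastic convolution. By the choice of $V_0$, we have $C_1e^{-\lambda s}h\le c_3V$.

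Young's inequality in $(t,x')$ bounds the $L^2$ norm of $\omega_2$ at level $s$ by $h(s)$ times that of its boundary values. Since $g\asymp e^{-L}$ for $|s|\le1$,
\[
N\int_1^T\!\!\int_{0<s<L/2}ge^{-2\lambda s}\omega_2^2\le CN\int_1^T\!\!\int gf^2.
\]
For $\omega_3$, note that $\eta*\eta^\epsilon$ is supported in the unit ball and is bounded in $C^1$. Also $e^{2\lambda s}\le Ce^{L+L'}g$ for $-1\le s\le L'+1$. The It\^o isometry and \eqref{eq:deaths} give $\E\|\omega_3(t)\|_2^2\le CN^{-2}e^{L+L'}\Lambda^4$. Hence
\[
\E\,N\int_1^T\!\!\int_{0<s<L/2}ge^{-2\lambda s}\omega_3^2\le C\frac{e^{L'}}N\Lambda^4T\le C\Lambda^{-5d-21}.
\]

Define $\zeta=\eta*f$ for $s\le0$, $\zeta=e^{-\lambda s}(\omega_2+|\omega_3|)$ for $0<s<L/2$, and $\zeta=0$ elsewhere. We have shown that $N\iint g\zeta^2\le\Lambda^{-5d}$ is likely. H\"older's inequality then gives
\[
N\iint g\min(\tilde u,\zeta)^p\le\Big(N\iint g\tilde u\Big)^{2-p}\Big(N\iint g\zeta^2\Big)^{p-1}\le C\Lambda^4\Lambda^{-5}.
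\]
Combining \eqref{eq:reduce}, \eqref{eq:back} and \eqref{eq:duhamel}, we obtain
\begin{equation}\label{eq:onlymain}
I(t)\le o(1)+CN\int_{T_0-1}^{t-1}\!\int_{0<s<L/2}ge^{-p\lambda s}\omega_1^p\,dx\,dt'.
\end{equation}

\emph{Step 3: lateral spreading.} Let $q_t(s,r)$ be the Dirichlet kernel of $\partial_s^2+\kappa^2$ on $(0,L')$. We claim that, for $s\le L/2$,
\begin{equation}\label{eq:kernel}
q_t(s,r)\le CL^{-3}s\min(r,L'-r)\quad(t\ge L^2/2),\qquad
|\partial_rq_t(s,L')|\le CL^{-3}s\quad(t>0).
\end{equation}
For $t\ge L^2/2$, both bounds follow from the sine series and $\kappa<\pi/L'$. For smaller $t$ the second follows by scaling. Indeed, the Poisson kernel of the unit interval is smooth up to $t=0$ away from its pole, and it vanishes at the other endpoint.

The kernel of the strip is $q_t$ times the heat kernel $\mathsf h_t$ of $\R^{d-1}$. Since $(d-1)(p-1)/2<1$,
\[
\int_0^T\|\mathsf h_t\|_p^p\,dt\le CT^{1-(d-1)(p-1)/2}.
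\]
By (G2) and the definition of $S$, the data that generate $\omega_1$ satisfy
\[
\int_{0<s<L'}\min(s,L'-s)\,\omega(1,x)\,dx+\int_1^t\!\int\omega(t',L',x')\,dx'\,dt'\le C\frac{e^L}N\big(Z+S(t)\big).
\]
So Minkowski's inequality and \eqref{eq:kernel} give, for each $s\le L/2$,
\[
\int_{T_0-1}^{t-1}\!\int\omega_1(t',s,x')^p\,dx'\,dt'\le C\Big(\frac{s\,e^L}{NL^3}\big(Z+S(t)\big)\Big)^pT^{1-(d-1)(p-1)/2}.
\]
Next, $\int_0^{L/2}ge^{-p\lambda s}s^p\,ds\le Ce^{-L}$, because $p\lambda$ is bounded below by a constant greater than $1$. Recall that $T\asymp L^3$ and $c_d=3+\frac32(d-1)$. Then \eqref{eq:onlymain} and \eqref{eq:widths} yield
\begin{equation}\label{eq:IS}
I(t)\le o(1)+C\big(Z+S(t)\big)^p\Big(\frac{e^L}{NL^{c_d}}\Big)^{p-1}\le o(1)+C\frac{(Z+S(t))^p}{(\log\Lambda)^7}.
\end{equation}

\emph{Step 4: the source at the far wall.} Take $G$ from Lemma~\ref{lem:weights} with $s_1=L'$. By (G4) and \eqref{eq:deaths}, the martingale part of $\sum_iG(s_i)$ has variance at most $Ce^{L'-L}\Lambda^4$. So it is likely to stay in $[-1,1]$. The drift is $\sum_i(G''-vG'+G-m_iG)(s_i)$, and $0\le\sum_iG(s_i)\le CZ$. By (G4) and (G5), for $t_1\le t_2\le T$,
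\begin{equation}\label{eq:tip}
\begin{split}
S(t_2)-S(t_1)\le{}&CZ\big(1+(t_2-t_1)(\ell^{-2}-L^{-2}+\ell^{-3})\big)\\
&+C\int_{t_1}^{t_2}\sum_iG(s_i)\big(m_i-V(s_i-s_0)\big)_+\,dt.
\end{split}
\end{equation}

First take $s_0=(1-\theta/4)L$ and $[t_1,t_2]=[0,T_0]$, so that $\ell\asymp L$. If $s_i\ge(1-\theta/3)L$, then $m_i\le N^{-\theta/3}$ by \eqref{eq:point}. Otherwise $G(s_i)\le Ce^{-\theta L/12}g_i$ by (G4). The integral in \eqref{eq:tip} is therefore $o(1)$ by \eqref{eq:likely}, and $S(T_0)\le CZ$.

Next take $s_0=0$ and $t_1=T_0$. Now $\ell^{-2}-L^{-2}\le CL^{-3}\log L$, and the integrand is at most $CQ$. Thus
\begin{equation}\label{eq:SI}
S(t)\le CZ\log\Lambda+CI(t),\qquad T_0\le t\le T.
\end{equation}

If $I(t)\le1$, then \eqref{eq:SI} gives $Z+S(t)\le C(\log\Lambda)^3$. Since $p\le2$, \eqref{eq:IS} improves the bound to $I(t)\le\frac12$. As $I$ is continuous and $I(T_0)=0$, we conclude that $I(T)\le1$.
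\end{proof}

\appendix
\section{Lemmas for Comparing the Particle Model with the SM}
\begin{proof}[Proof of Lemma~\ref{lem:local}]
(a) Let $n$ be the number of particles in $B(x,r_0\epsilon/2)$. Only these contribute to $u(x)$, so $u(x)\le Cn/M$. Each of them has $m_i\ge c(n-1)/M\ge c_1u(x)-C/M$. Multiply by $\eta_i(x)$ and sum.

(b) Let $D(x)$ be the average of $u$ over $B(x,3\epsilon)$. The ball $B(x,2\epsilon)$ contains at most $CMD(x)$ particles. Hence $2m_i\le C_KD(x)$ whenever $|x-x_i|\le\epsilon$, with $C_K$ independent of $g$. Averaging over $x\in B(x_i,\epsilon)$, we bound the left side by
\[
CN\int gD\,(C_KD-V/e)_+\le CN\int g\,(D-c'V)_+^2,\qquad c'=\frac1{2eC_K}.
\]
By Jensen's inequality, $(D-c'V)_+^2$ is at most the average of $(u-c'e^{-3}V)_+^2$ over $B(x,3\epsilon)$. Take $c_2=c'e^{-3}$.

(c) Divide the cube into $O(\epsilon^{-d})$ cells of diameter less than $r_0\epsilon$. A cell that contains a particle with $m_i\le b$ contains at most $CbM+1$ particles. Now use $M\ge1$.
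\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:SM}]
By \eqref{eq:u} and Lemma~\ref{lem:local}(a),
\[
du\le(\Delta u+ru-c_1u^2)\,dt+d\mathcal M,\qquad r=1+C/M\le\log3.
\]
Fix $t\ge1$. On $[t-1,t]$ let $\bar u$ solve the local equation
\[
\partial_t\bar u=\Delta\bar u+r\bar u-c_1\bar u^2,\qquad\bar u(t-1)=u(t-1),
\]
and put $f(t)=(u(t)-\bar u(t))_+$. Comparison with the logistic equation started from $+\infty$ gives $\bar u(t)\le r/(c_1(1-e^{-r}))\le C_1$. Comparison with the linear equation gives $\bar u(t)\le3e^\Delta u(t-1)$. The kernel of $3e^\Delta$ is at most $\Gamma*\eta$, so \eqref{eq:cmp} follows.

Let $\phi=(u-\bar u)_+$ on $[t-1,t]$. It vanishes initially and has compact support. We have $2\phi\Delta(u-\bar u)\le\Delta\phi^2$ and $\phi(u^2-\bar u^2)\ge0$. The function $y\mapsto y_+^2$ has a $2$-Lipschitz derivative, so its It\^o correction is at most the quadratic variation in \eqref{eq:u}. Hence the drift of $N\int g\phi^2$ is at most
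\[
CN\int g\phi^2+\frac C{N\epsilon^{d+2}}\sum_ig(\cdot,x_i)(1+m_i).
\]
Stopping at $\tau$ and applying Gronwall's lemma, we get
\[
\E\Big[\1_{t\le\tau}N\int gf(t)^2\Big]\le CN^{-\theta}\,\E\int_{t-1}^t\1_{t'\le\tau}\sum_ig(t',x_i)(1+m_i)\,dt'.
\]
Integration over $t$ completes the proof.
\end{proof}

\section{Construction of the Weights}
\begin{proof}[Proof of Lemma~\ref{lem:weights}]
Let $\beta\in[\gamma-1,\gamma]$. All constants below are uniform in $\beta$. Let $\sigma$ solve
\[
\sigma''=\beta^2\min(1,e^{-s/2})\,\sigma
\]
and be a positive multiple of $e^{\beta s}$ for $s\le0$. It is increasing and convex, and $\sigma''\ge2V\sigma$. The coefficient decays exponentially, so $\sigma'$ has a finite limit at $+\infty$, which we normalize to be $1$. Then $0<\sigma'\le1$. For $s\ge0$ we have $\sigma(s)=s+O(1)$ and $\sigma\asymp1+s$.

For large $\ell$ put $k=\pi/(2\sigma(\ell/2))=\pi/\ell+O(\ell^{-2})$, and define
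\[
\varphi_\ell(s)=k^{-1}\sin(k\sigma(s))\quad(s\le\ell/2),\qquad\varphi_\ell(s)=\varphi_\ell(\ell-s)\quad(s\ge\ell/2).
\]
This function is $C^2$, with $\varphi_\ell\asymp\sigma(\min(s,\ell-s))$ and $|\varphi_\ell'|+|\varphi_\ell''|\le C\varphi_\ell$. For $s\le\ell/2$,
\[
\varphi_\ell''=\cos(k\sigma)\sigma''-k^2(\sigma')^2\varphi_\ell\ge\big(2V\cos(k\sigma)-k^2\big)\varphi_\ell.
\]
The cosine is nonnegative, and it is at least $\frac12$ for $s\le\ell/4$. For $s\ge\ell/4$ we have $V(s)\le V_0e^{-\ell/8}$. By symmetry there is a constant $C_2$ such that, on all of $\R$,
\begin{equation}\label{eq:well}
\varphi_\ell''\ge\big(V(s)+V(\ell-s)-\pi^2/\ell^2-C_2\ell^{-3}\big)\varphi_\ell.
\end{equation}

Now define $\lambda>0$ by $1-\lambda^2=\pi^2/L^2+(C_2+1)L^{-3}$, and take $v=2\lambda$ and $\beta=\gamma-\lambda\ge2$. For any function $\varphi$,
\[
(\partial_s^2-v\partial_s+1)(e^{\lambda s}\varphi)=e^{\lambda s}\big(\varphi''+(1-\lambda^2)\varphi\big).
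\]
Note that $e^{\lambda s}\asymp e^s$ for $|s|\le L+1$.

\emph{The function $g$.} Let $g_0=e^{\lambda(s-L)}\varphi_L$. By \eqref{eq:well},
\[
g_0''-vg_0'+g_0\ge\big(V(s)+V(L-s)+L^{-3}\big)g_0.
\]
The logarithmic derivative of $g_0$ is at least $\lambda$ for $s\le L/2$, and at least $\lambda-C/(1+L-s)$ on $[L/2,L]$. At $s=L$ it equals $\lambda-\beta+o(1)<0$. So it first takes the value $\frac14$ at some $s_*\in[L-C,L]$. For a small constant $\delta$, let $g=\delta g_0$ on $s\le s_*$, and continue $g$ by its tangent line for $s\ge s_*$. Then (G1) and (G2) hold.

For $s\le s_*$ we have $g_0\le CV(L-s)$. Thus, if $\delta$ is small,
\[
(g')^2+\tfrac12g^2\le C\delta g_0g\le V(L-s)g.
\]
Since $1-e^{-g}\ge g-\frac12g^2$, this proves (G3) for $s\le s_*$. For $s\ge s_*$ put $\delta_1=g(s_*)\asymp\delta$. There $g''=0$, $g'=\delta_1/4$ and $1-e^{-g}\ge\frac34\delta_1$, so $\mathcal R\ge\delta_1/8$. If also $g\le L$, then $(V+L^{-3})g\le2L^{-2}$. This proves (G3).

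\emph{The function $G$.} Let $G=e^{\lambda(s-L)}\varphi_\ell(s-s_0)$. Property (G4) follows from $\varphi_\ell\asymp\sigma(\min(s,\ell-s))$, from (G2), and from $\beta\ge2$. Property (G5) follows from \eqref{eq:well}, because $V(s_1-s)\ge1$ for $|s-s_1|\le1$.
\end{proof}

\end{document}
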